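\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\ka}{\mathfrak a}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\wD}{\widetilde D}
\DeclareMathOperator{\diam}{diam}
\newcommand{\step}[2]{\par\smallskip\noindent\emph{Step #1. #2.}}

\begin{document}

\title[The conformally covariant metric on the loops of $\CLE_\kappa$]{The conformally covariant metric on the loops of $\CLE_\kappa$ for $\kappa\in(8/3,4)$:\\ existence and uniqueness}
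\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\kappa\in(8/3,4)$ we construct a geodesic metric on the conformal loop ensemble $\CLE_\kappa$ in which each loop is a single point. The metric is a local, measurable function of the $\CLE_\kappa$ and is conformally covariant with an exponent $\alpha(\kappa)\in(0,1)$. We prove that these properties determine the exponent and, up to a constant factor, the metric. We also prove that the metric is the limit in probability of an explicit first passage percolation. This confirms a prediction of Kammerer, Kavvadias, Miller and Tian, who constructed the conformally invariant metric at $\kappa=4$. Their construction uses the uniform exploration and the limit $\kappa\downarrow4$. Neither is available for $\kappa<4$, and we work with the Brownian loop soup instead.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
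\tableofcontents

\section{Introduction}

\subsection{Overview}

For $\kappa\in(8/3,4]$, the \emph{conformal loop ensemble} $\CLE_\kappa$ is a dense random family of disjoint simple loops whose law is conformally invariant \cite{She09,SW12}. There are two natural ways to measure distances in it. If the loops are obstacles, one obtains the chemical distance on the carpet \cite{Mil21,MT25}. If the loops can be crossed for free, one obtains a distance \emph{between loops}. For planar maps with large faces, these correspond to the graph distance \cite{CMR25} and to the dual graph distance \cite{BC17,Kam24}. This paper is about the second kind of distance. It has no obvious definition, since no two loops touch and any path from one loop to another meets infinitely many others.

At $\kappa=4$ the problem has recently been solved. Werner and Wu \cite{WW13} defined the distance from a loop to the boundary through their uniform exploration. Kammerer, Kavvadias, Miller and Tian \cite{KKMT1,KKMT2,KKMT3} extended it to a conformally invariant geodesic metric, which they obtained from the adjacency graph of $\CLE_\kappa$ as $\kappa\downarrow4$. They showed that it is unique and determined by the loops. (The metric had also been found by Sheffield, Watson and Wu in unpublished work.) In \cite[Section~1.1]{KKMT1} and \cite[Section~1.1]{KKMT3} they predicted that the loops of $\CLE_\kappa$ carry a conformally \emph{covariant} metric for every $\kappa\in(8/3,4)$. We prove this, together with uniqueness.

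\begin{theorem}[See Theorems~\ref{thm:exist} and~\ref{thm:unique} for precise statements]
Let $\kappa\in(8/3,4)$. Up to a constant factor, there is exactly one local, conformally covariant, geodesic metric on the space obtained by contracting each loop of a $\CLE_\kappa$ to a point. It is the renormalized limit of the cheapest way to travel between loops by small jumps.
\end{theorem}

We do not compute the covariance exponent, and we make no claim about convergence of lattice models or planar maps.

\subsection{Constructions of random metrics in the plane}

Our general plan is the one developed for the Liouville quantum gravity metric. One first proves tightness \cite{DDDF20}. Following Gwynne and Miller \cite{GM21}, one then shows that any two limits are bi-Lipschitz equivalent, and that the optimal Lipschitz constants coincide because geodesics can be forced through shortcuts; see also \cite{DG23}. This plan has been carried out for the chemical distances of CLE \cite{MT25,MY25}. It has also been carried out for critical long-range percolation by Ding, Fan and Huang \cite{DFH23}, where, as here, the shortcuts form a scale invariant Poisson process.

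The main difficulty in our setting is that the distance across an annulus can be zero, or positive and arbitrarily small, and geodesics seek out the places where this happens. So one cannot cover a geodesic by annuli in which the distances across and around are comparable. We use two ideas in place of that argument.

The first is that adding one more scale of Brownian loops increases the probability of any monotone event by a fixed multiple of its variance (Lemma~\ref{lem:threshold}). This compares low and high quantiles of crossing costs, and replaces the usual Russo--Seymour--Welsh and concentration arguments.

The second is that a geodesic which crosses a square too cheaply can accumulate length in only a few of its subsquares, namely where it passes from one large loop to another (Proposition~\ref{prop:cover}). Cheap squares therefore have few descendants and can be counted against the expensive ones. This is in the spirit of Miermont's covering of the exceptional points of a geodesic in the Brownian sphere \cite{Mie13}. No arm exponent is needed.

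Two further ingredients are borrowed. The concave cost of a jump in \eqref{eq:approx} acts as a cut-off, an idea related to the method of Khristoforov, Kleptsyn and Triestino \cite{KKT16}. Lemmas~\ref{lem:adm} and~\ref{lem:pos} adapt the sprinkling and the conformal radius iteration that Sheffield and Werner \cite{SW12} used to separate loop soup clusters.

\subsection{Setup}

We fix $\kappa\in(8/3,4)$. A \emph{domain} is a bounded, simply connected, open subset of $\C$. Let $\Gamma$ be a non-nested $\CLE_\kappa$ in a domain $U$. A \emph{hull} is the closed region bounded by a loop of $\Gamma$. We partition $\C$ into \emph{classes}: the hulls, the set $U^c$, and the remaining single points. We write $x\sim y$ when $x$ and $y$ lie in the same class. For a domain $V\subset U$, we let $V^\star$ be $V$ minus the closure of the union of the hulls not contained in $V$.

A pseudometric $D$ on $\C$ is \emph{compatible} with $\Gamma$ if it is continuous, if $D(x,y)=0$ exactly when $x\sim y$, and if the compact metric space $(\C/{\sim},D)$ is geodesic. Such a $D$ induces the quotient topology. A \emph{path} is a continuous map $\gamma$ from an interval to $\C/{\sim}$, whereas a \emph{curve} is a continuous map to $\C$. The \emph{trace} of a path is the union of the classes it visits, which is a connected set. Paths of finite length are parameterized by length, and then $\gamma(t)$ is a single point for almost every $t$.

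To \emph{collapse} finitely many sets means to replace $D$ by the largest pseudometric below $D$ that vanishes on each of them. For one set $E$ this gives
\[
(D/E)(x,y)=\min\{D(x,y),\,D(x,E)+D(E,y)\}.
\]

The boundary of $U$ is a single point of our space, as for the metric $D^\partial$ of \cite{KKMT1}. A version in which the boundary cannot be used is obtained by minimizing length over paths in $U$.

\subsection{Main results}

\begin{definition}\label{def:axioms}
A \emph{$\CLE_\kappa$ loop metric with exponent $\alpha>0$} is a measurable map $(U,\Gamma)\mapsto D^U_\Gamma$ with the following properties whenever $\Gamma$ is a $\CLE_\kappa$ in a deterministic domain $U$.
\begin{enumerate}[label=(\Roman*)]
\item \textbf{(Geodesic metric)} Almost surely, $D^U_\Gamma$ is compatible with $\Gamma$.
\item \textbf{(Locality)} For each deterministic domain $V\subset U$, a.s.\ every component $W$ of $V^\star$ satisfies $D^U_\Gamma/W^c=D^W_{\Gamma|_W}$.
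\item \textbf{(Conformal covariance)} For each deterministic conformal map $\phi$ from $U$ onto a domain, a.s.\ the following holds. If $\gamma$ is a path in $U$ of finite $D^U_\Gamma$-length, then the $D^{\phi(U)}_{\phi(\Gamma)}$-length of $\phi\circ\gamma$ is $\int|\phi'(\gamma(t))|^\alpha\,dt$.
\end{enumerate}
\end{definition}

A \emph{route} from $x$ to $y$ is a finite sequence of \emph{jumps} $(x_i,y_i)_{i\le n}$ with $x\sim x_1$, $y_i\sim x_{i+1}$ and $y_n\sim y$. For $\beta\in(0,1]$ and $\eps>0$, set
\begin{equation}\label{eq:approx}
d^U_\eps(x,y)=\inf\sum_i|x_i-y_i|^\beta,\qquad \ka_\eps=\EE\big[d^\DD_\eps(0,\partial\DD)\big],
\end{equation}
where the infimum is over routes whose jumps have size at most $\eps$, and $\DD$ is the unit disk.

\begin{theorem}[Existence and convergence]\label{thm:exist}
There exist $\alpha=\alpha(\kappa)\in(0,1)$ and a $\CLE_\kappa$ loop metric $D$ with exponent $\alpha$ such that the following holds. For every $\beta\in(0,\alpha)$ and every domain $U$, the functions $\ka_\eps^{-1}d^U_\eps$ converge to $D^U_\Gamma$ in probability, uniformly on $\C\times\C$, as $\eps\to0$. Moreover, $\ka_\eps$ is regularly varying with index $\beta-\alpha$.
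\end{theorem}

\begin{theorem}[Uniqueness]\label{thm:unique}
Let $\wD$ be a $\CLE_\kappa$ loop metric with any exponent $\widetilde\alpha>0$. Then $\widetilde\alpha=\alpha(\kappa)$, and there is a constant $c>0$ such that $\wD^U_\Gamma=cD^U_\Gamma$ a.s.\ for every $U$. This remains true if \textup{(III)} is assumed only for the maps $z\mapsto rz+w$ with $r>0$.
\end{theorem}

\begin{corollary}[Geometry of the metric]\label{cor:geom}
Almost surely, $(\C/{\sim},D^U_\Gamma)$ is homeomorphic to the two-dimensional sphere, and $D^U_\Gamma$ is locally H\"older continuous in $U$ with every exponent less than $\alpha$. For every nontrivial geodesic, the set of its points in $U$ outside the hulls has Hausdorff dimension $\alpha$.
\end{corollary}

\subsection{Outline}\leavevmode

\smallskip\noindent\emph{Section~\ref{sec:prelim}: Preliminaries.} We recall the loop soup construction of CLE and prove the variance inequality.

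\smallskip\noindent\emph{Section~\ref{sec:tight}: Tightness and positivity.} We prove matching upper and lower bounds for $d^U_\eps$.

\smallskip\noindent\emph{Section~\ref{sec:weak}: Weak metrics and reduction of the main results.} We list the properties shared by subsequential limits and by loop metrics. We state that any two metrics with these properties are proportional (Theorem~\ref{thm:weak}), and we deduce Theorems~\ref{thm:exist} and~\ref{thm:unique}.

\smallskip\noindent\emph{Section~\ref{sec:cover}: Covering geodesics by good squares.} We prove the counting estimate, the bi-Lipschitz equivalence, and Corollary~\ref{cor:geom}.

\smallskip\noindent\emph{Section~\ref{sec:opt}: Equality of the Lipschitz constants.} We prove Theorem~\ref{thm:weak} by resampling finitely many Brownian loops.

\smallskip
Constants $c,C$ may change from line to line. For a disk $V=B(z,r)$ we write $V/n=B(z,r/n)$. Probability spaces are complete.

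\section{Preliminaries}\label{sec:prelim}

\subsection{The Brownian loop soup}

A \emph{grain} is a Brownian loop together with everything it disconnects from infinity. Let $\nu$ be the measure on grains induced by the Brownian loop measure on $\C$ \cite{LW04}, normalized so that the critical intensity is $1$. Let $\omega$ be a Poisson process with intensity $\theta\nu$, where
\[
\theta=(3\kappa-8)(6-\kappa)/(2\kappa)\in(0,1).
\]
We write $\omega_U$ for the grains contained in $U$. A superscript $s$ keeps only the grains of diameter at most $s$. A \emph{chain} is a finite sequence of grains in which consecutive grains meet, and \emph{clusters} are defined by chains. We use the following facts.

\begin{enumerate}[label=(P\arabic*)]
\item The measure $\nu$ is invariant under similarities. The grains that meet a bounded set and have diameter in a compact subset of $(0,\infty)$ have finite mass. If $T$ is a closed disk or a simple polygonal arc and $O$ is a neighborhood of $T$, then $\nu\{\ell:T\subset\ell\subset O\}>0$. Summing over scales gives $b_0>0$ such that
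\begin{equation}\label{eq:covering}
\nu\{\ell: B(0,r)\subset\ell,\ \diam\ell\le1\}\ge b_0\log(1/r)-C .
\end{equation}

\item There is $b_1>0$ such that $\nu\{\ell:\partial\ell\cap B(0,r)\neq\emptyset,\ \diam\ell\ge1\}\le Cr^{b_1}$ for $r\le1$. This is the bound obtained in the proof of thinness in \cite[Section~2.2]{NW11}.

\item Fill the closures of the clusters of $\omega_U$. The maximal sets so obtained are the hulls of a $\CLE_\kappa$ in $U$ \cite{SW12}. They are disjoint closed Jordan domains in $U$, and a fixed point is a.s.\ interior to one of them. Only finitely many hulls of diameter larger than a given $\delta>0$ meet a given compact subset of $U$; in a disk there are only finitely many in all. Given $V^\star$, the loops in its components form independent CLEs. By approximation with dyadic squares, the same Markov property holds in the complement of a \emph{stopping set}. By this we mean a closed connected union of classes $B\supset U^c$ such that, for each open $V$, the event $\{B\cap\overline V=\emptyset\}$ and the set $B$ on this event are determined by the hulls not contained in $V$.

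\item For any intensity less than $1$ and any round annulus with closure in a disk $U$, the probability that a chain of $\omega_U$ crosses the annulus is less than $1$. The maximal number of crossing chains with no grain in common has an exponential tail. See \cite[Lemma~9.6]{SW12} and its proof. (That lemma concerns unfilled loops. Filling only adds the crossings by grains that contain the inner disk. Their number is Poisson, and the Harris inequality applies.)
\end{enumerate}

The law of $\omega_U^s$ is that of $\omega_U$ conditioned on an event of positive probability. So it also defines hulls and classes, which we call the hulls and classes \emph{of $(U,s)$}.

\subsection{Raising the cutoff}

A set $\mathsf A$ of configurations is \emph{monotone} if $\xi'\in\mathsf A$ whenever $\xi\in\mathsf A$ and each grain of $\xi$ is contained in a grain of $\xi'$.

\begin{lemma}\label{lem:threshold}
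There are $L>1$ and $\vartheta>0$ such that, for every monotone $\mathsf A$, the function $f(s)=\PP[\omega^s\in\mathsf A]$ satisfies
\[
f(Ls)\ge f(s)+\vartheta f(s)(1-f(s)).
\]
In particular, for each $p>0$ there is $\delta>0$, independent of $\mathsf A$, such that $f(\delta)\ge p$ implies $f(1)\ge1-p$.
\end{lemma}

\begin{proof}
Tile the plane by squares of side $s$, and assign each grain to the square containing its barycenter. Call a square \emph{covered} if a grain of $\omega^{Ls}\setminus\omega^s$ assigned to it contains its closed $s$-neighborhood. By (P1), for a suitable $L$ the squares are covered independently with a probability $\vartheta>0$ that does not depend on $s$. These events are independent of $\omega^s$.

Let $\xi$ be obtained from $\omega^s$ by resampling the grains assigned to covered squares. Every grain of $\omega^s$ or of $\xi$ is contained in a grain of $\omega^{Ls}$. Hence
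\[
f(Ls)\ge 2f(s)-\PP[\omega^s\in\mathsf A,\ \xi\in\mathsf A].
\]
Let $\one_{\mathsf A}(\omega^s)=\sum_SF_S$ be the orthogonal decomposition of Hoeffding and Efron--Stein \cite{ES81}, indexed by finite sets of squares. The last probability equals $\sum_S(1-\vartheta)^{|S|}\EE[F_S^2]$, which is at most $f(s)^2+(1-\vartheta)f(s)(1-f(s))$.
\end{proof}

\begin{corollary}\label{cor:small}
The largest diameter of a hull of $(\DD,s)$ tends to $0$ in probability as $s\to0$.
\end{corollary}

\begin{proof}
The crossing of a given annulus by a chain is monotone, and $f(1)<1$ by (P4). So $f(s)\to0$. Take a union bound over finitely many small annuli.
\end{proof}

\section{Tightness and positivity}\label{sec:tight}

\subsection{Crossing costs}

Fix $\beta\in(0,1]$ and $\eps\in(0,\infty]$. The \emph{cost} of a compact set relative to a collection of grains is the infimum of $\sum_i(\diam E_i)^\beta$ over its covers by finitely many of these grains and finitely many compact sets $E_i$ of diameter at most $\eps$. Cost is subadditive. The $d^U_\eps$-diameter of a connected compact set is at most its cost relative to $\omega_U$.

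Let $X_\eps(r)$ be the infimum of the costs, relative to $\omega^r$, of the curves crossing $[0,3r]\times[0,r]$ lengthwise. By scaling, $X_\eps(r)$ has the law of $r^\beta X_{\eps/r}(1)$.

\begin{lemma}\label{lem:peierls}
There is $p_0>0$ such that, for all $t>0$ and integers $n\ge1$, the bound $\PP[X_\eps(r/n)\le t]\ge1-p_0$ implies $\PP[X_\eps(r)>Cn^2t]\le Ce^{-n}$.
\end{lemma}

\begin{proof}
Tile the plane by squares of side $r/n$, and take every second square in each direction as a site. A site is joined to its four neighbors by rectangles made of three squares. Declare it open if all four are crossed lengthwise at cost at most $2t$ relative to $\omega^{r/n}$. These four crossings then form a connected set. Sites are open with probability at least $1-4p_0$, and their range of dependence is bounded. For small $p_0$, the Peierls argument gives an open crossing of the large rectangle outside an event of probability $Ce^{-n}$. It uses at most $Cn^2$ sites.
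\end{proof}

Let $q(\eps)=\inf\{t:\PP[X_\eps(1)\le t]\ge1-p_0\}$. This function is non-increasing. Lemma~\ref{lem:peierls} with a fixed large $n$ gives $q(\eps)\le Cq(2\eps)$. We call $\beta$ \emph{admissible} if $q(\infty)>0$.

\begin{lemma}\label{lem:adm}
If $\beta$ is not admissible, then $X_\infty(r)=0$ a.s.\ for every $r$. Every $\beta\le b_0(1-\theta)/2$ is admissible.
\end{lemma}

\begin{proof}
For the first claim, let $t\to0$ and then $n\to\infty$ in Lemma~\ref{lem:peierls}. For the second, add an independent soup of intensity $(1-\theta)/2$. By \eqref{eq:covering}, a set of diameter $d\le1$ lies in a new grain of diameter at most $1$, except with probability $Cd^\beta$. If $X_\infty(1)=0$ a.s., a union bound over the sets $E_i$ shows that the rectangle is a.s.\ crossed by a chain of the combined soup, made of grains of diameter at most $1$. The combined intensity is less than $1$, so this contradicts (P4).
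\end{proof}

This is the step that requires $\kappa<4$. From now on $\beta$ is admissible.

\subsection{Upper and lower bounds}

Let $Y_\eps(z,r)$ be the supremum, over $x,y\in B(z,r)$, of the infimal cost relative to $\omega_{B(z,20r)}$ of a connected compact set containing $x$ and $y$.

\begin{lemma}\label{lem:holder}
For $T\ge1$ we have
\begin{equation}\label{eq:diam}
\PP\big[Y_\eps(z,r)>CT^2r^\beta q(\eps/r)\big]\le Ce^{-T}.
\end{equation}
For each domain $U$, with constants depending on $U$ but not on $\eps$,
\begin{equation}\label{eq:holder}
\PP\big[d^U_\eps(x,y)\le CT^2q(\eps)|x-y|^{\beta/2}\text{ for all }x,y\big]\ge1-Ce^{-T}.
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{eq:diam} we may take $z=0$ and $r=1$. For each $j\ge0$, consider the $O(4^j)$ rectangles in $B(0,10)$ made of three dyadic squares of side $2^{-j}$. Apply Lemma~\ref{lem:peierls} with $n=\lceil T+2j\rceil$ and use that $q$ is non-increasing. Outside an event of probability $Ce^{-T}$, for every $j$ all of these rectangles are crossed at cost at most $C(T+j)^22^{-j\beta}q(\eps)$. Two points of $\DD$ can be joined using a bounded number of crossings of each scale $j\le J$ and two sets of diameter $O(2^{-J})$. Summing and letting $J\to\infty$ gives \eqref{eq:diam}.

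A second union bound gives $Y_\eps(z,2^{-j})\le C(T+j)^22^{-j\beta}q(\eps)$ for all $j\ge0$ and all $z\in2^{-j-2}\Z^2\cap U$. This proves \eqref{eq:holder} when $|x-y|$ is at most a small multiple of the distance from $x$ to $U^c$. Otherwise we join each point to $U^c$ along a shortest segment. This segment is covered by disks $B(z,2^{-j})$ with $B(z,20\cdot2^{-j})\subset U$, boundedly many for each $j$, and we sum the same bounds.
\end{proof}

\begin{lemma}\label{lem:lower}
There is $c>0$ such that $\PP[d^\DD_\eps(\DD/2,\partial\DD)\ge cq(\eps)]\ge c$ for all $\eps$.
\end{lemma}

\begin{proof}
\step{1}{Small grains give no cheap curve}
Let $t=q(\eps)/400$. Let $\mathsf E_\delta$ be the event that some curve in $\overline\DD$ of diameter at least $1/10$ has cost less than $t$ relative to $\omega^\delta$. We claim that $\PP[\mathsf E_\delta]\le1/2$ for some $\delta$ independent of $\eps$.

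Let $\rho=1/100$. By \eqref{eq:covering}, we can choose $\eta<\rho$ so that a disk of radius $\eta$ lies in a grain of $\omega^1$ with probability at least $1-p_0/1000$. Let $\mathsf A$ be the monotone event that some curve in $B(0,2\rho)$ joins $B(0,\eta)$ to $B(\rho,\eta)$ at cost less than $t$. By stopping a curve when it reaches distance $\rho$ from its starting point, we see that $\mathsf E_\delta$ implies one of $C(\eta)$ images of $\mathsf A$ under rigid motions. So if $\PP[\mathsf E_\delta]>1/2$, then $\PP[\omega^\delta\in\mathsf A]\ge1/(2C(\eta))$. For small $\delta$, Lemma~\ref{lem:threshold} then gives $\PP[\omega^1\in\mathsf A]\ge1-p_0/1000$.

Consider the disks $B(j\rho+\mathrm i/2,\eta)$ for $-1\le j\le301$. With probability at least $1-p_0$, each lies in a grain of $\omega^1$ and consecutive ones are joined as in $\mathsf A$. Then $X_\eps(1)\le302t<q(\eps)$. This contradicts the definition of $q$ and proves the claim.

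\step{2}{Conclusion}
With probability bounded below, $\mathsf E_\delta$ fails and $\omega_\DD=\omega_\DD^\delta$, since these events are independent. All hulls then have diameter at most $1/10$, because chains have zero cost. Take a route from $\DD/2$ to $\partial\DD$. Draw its jumps as segments, stop it when it reaches $\partial\DD$, and shorten the jumps so that each hull used is entered and left on its boundary. The boundary of a hull lies in the closure of its cluster, so each passage through a hull can be replaced by a curve of arbitrarily small cost. We obtain a curve of diameter at least $1/10$. Hence the route costs at least $t$.
\end{proof}

The last two lemmas show that $\ka_\eps$ is comparable to $q(\eps)$. Thus
\begin{equation}\label{eq:norm}
c\le\ka_{2\eps}\le\ka_\eps\le C\ka_{2\eps}.
\end{equation}
Moreover, the functions $\ka_\eps^{-1}d^U_\eps$ are tight for the uniform topology, and their suprema are uniformly integrable.

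\subsection{Positivity}

\begin{lemma}\label{lem:pos}
For every domain $U$ and compact set $F\subset U$,
\[
\lim_{t\to0}\limsup_{\eps\to0}\PP[d^U_\eps(F,\partial U)\le t\ka_\eps]=0 .
\]
\end{lemma}

\begin{proof}
Suppose instead that $\PP[d^U_\eps(F,\partial U)< t_\eps\ka_\eps]\ge p>0$ along a sequence $\eps\to0$, with $t_\eps\to0$.

\step{1}{Transfer to other domains}
Fix $z_0\in U$. For a domain $\Omega\subset\DD$ containing $0$, let $\psi_\Omega\colon U\to\Omega$ be conformal with $\psi_\Omega(z_0)=0$ and $\psi_\Omega'(z_0)>0$. Let $\eta>0$. A connected subset of $\Omega$ that stays at distance $\eta$ from $\partial\Omega$ has hyperbolic diameter at most $C\eta^{-2}$, as one sees by covering it with squares of side $\eta/10$. Let $O\subset U$ be a hyperbolic neighborhood of $F$ of radius larger than this.

Stop a route from $F$ to $\partial U$ when it reaches $\partial O$, and apply $\psi_\Omega$. The image comes within $\eta$ of $\partial\Omega$. By the Cauchy estimates, $|\psi_\Omega'|\le C(\eta)$ on $\overline O$, uniformly in $\Omega$. We split each image jump into boundedly many jumps of size at most $\eps$. Thus a CLE in $\Omega$ has, with probability at least $p$, a route in $\Omega$ of cost at most $C(\eta)t_\eps\ka_\eps$ from $\psi_\Omega(F)$ to a point within $\eta$ of $\partial\Omega$.

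\step{2}{Growing a ball from the boundary}
By Lemma~\ref{lem:lower}, $\PP[d_\eps^\DD(\DD/2,\partial\DD)>c_0\ka_\eps]\ge c_0$ for some $c_0>0$. For $0\le j\le n$, let $\Omega_j$ be the component of $0$ in $\{d^\DD_\eps(\cdot,\partial\DD)>jc_0\ka_\eps/n\}$. Let $\zeta_j\in[0,1]$ be its conformal radius at $0$, with $\zeta_j=0$ if there is no such component. Then $\EE[\zeta_j]\ge c_0/2$. Closed $d_\eps^\DD$-balls around $\partial\DD$ are stopping sets. So, given $\Omega_j$, the event of Step~1 occurs in $\Omega_j$ with probability at least $p$. Call it $\mathsf S_j$.

Let $\mathsf H$ be the event that $d_\eps^\DD(x,y)\le c_0\ka_\eps/(2n)$ whenever $|x-y|\le\eta$. Given $n$, we use \eqref{eq:holder} to choose $\eta$ with $\PP[\mathsf H^c]\le pc_0/4$. We then take $\eps$ so small that $C(\eta)t_\eps\le c_0/(2n)$. On $\mathsf S_j\cap\mathsf H$, the simply connected set $\Omega_{j+1}$ omits a point of $\psi_{\Omega_j}(F)$. This forces $\zeta_{j+1}\le\lambda\zeta_j$ for some $\lambda<1$ depending only on $(U,F,z_0)$. Therefore
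\[
1\ge\sum_{j<n}\EE[\zeta_j-\zeta_{j+1}]\ge n(1-\lambda)pc_0/4,
\]
which is false for large $n$.
\end{proof}

\section{Weak metrics and reduction of the main results}\label{sec:weak}

\subsection{Weak pairs}

Subsequential limits are not yet known to be functions of $\omega$ or to scale exactly, so we need a weaker notion than Definition~\ref{def:axioms}. Fix a countable family $\cU$ of domains containing all disks with rational center and radius. Cutoffs $s$ are positive rationals or $\infty$, and we omit the superscript $\infty$.

\begin{definition}\label{def:weak}
A \emph{weak metric} is a family $(D^s_U)_{U\in\cU,\,s}$ coupled with $\omega$, together with a positive \emph{scale function} $a$ on the rationals of $(0,1]$, such that the following hold.
\begin{enumerate}[label=(W\arabic*)]
\item Almost surely, $D_U^s$ is compatible with the hulls of $(U,s)$.
\item If $V\subset U$ and $s\le s'$, then a.s.\ $D_V^s$ and $D_U^{s'}$ give the same length to every path in $V$ that visits only classes common to $(V,s)$ and $(U,s')$.
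\item The function $a(r)/r^\beta$ is non-decreasing for some $\beta\in(0,1]$, and $a(2r)\le Ca(r)$. For all $p,\delta>0$ there is $\tau>0$ such that each rational disk $V$ of radius $r\le1$ has the following properties with probability at least $1-p$. If $|u-v|\le\tau r$, then $D_V(u,v)\le\delta a(r)$. If $D_V(u,v)\le\tau a(r)$, then some class is within distance $\delta r$ of both $u$ and $v$.
\end{enumerate}
Given two weak metrics $D,\wD$ coupled with the same $\omega$ and an open set $O$, let $\cF_O$ be generated by $(\omega_V,D^s_V,\wD^s_V)$ for all $s$ and all rational disks $V\subset O$. The two metrics form a \emph{weak pair} if the following also holds.
\begin{enumerate}[label=(W\arabic*),start=4]
\item Disjoint open sets have independent $\sigma$-algebras $\cF_O$. The law of the family indexed by disks is invariant under rational translations. Each triple $(\omega_U^s,D^s_U,\wD^s_U)$ is independent of $\omega\setminus\omega^s$.
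\end{enumerate}
\end{definition}

The rest of the paper, from Section~\ref{sec:cover} on, proves the following result.

\begin{theorem}\label{thm:weak}
For every weak pair there is a deterministic $c>0$ such that $\wD_U=cD_U$ a.s.\ for all $U\in\cU$.
\end{theorem}

\begin{proposition}\label{prop:examples}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Take two admissible exponents and two sequences $\eps\to0$. For each, apply \eqref{eq:approx} to all $(U,s)$ and divide by $\ka_\eps$. Along a subsequence, these two families converge in law, jointly with $\omega$, to a weak pair.
\item Any two loop metrics, applied to the hulls of each $(U,s)$, form a weak pair. Here \textup{(III)} is needed only for scalings and translations.
\end{enumerate}
\end{proposition}

\begin{proof}
\step{1}{Limits satisfy (W1)}
Tightness was proved above. Since the law of $\omega$ is fixed, the convergence holds jointly with any measurable function of $\omega$. By conditioning, it is enough to treat $s=\infty$. A limit $D_U$ is continuous and vanishes on classes. It has midpoints, because one jump costs at most $\eps^\beta=o(\ka_\eps)$. So the compact quotient is geodesic.

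Let $V\subset U$ be a deterministic domain and $W$ a component of $V^\star$. Then $d^U_\eps/W^c=d^W_\eps$. By (P3) and Lemma~\ref{lem:pos}, applied conditionally on $W$, a.s.\ $D_U(v,W^c)>0$ for all $v\in W$.

Now let $u\not\sim v$ with $v\in U$. Join $u$ to $U^c$ by a connected finite union of closed dyadic squares that avoids the class of $v$. Remove these squares from $U$ and let $V$ be the component of $v$. Then $v\in V^\star$ and $u\notin V$. Only countably many $V$ arise in this way, so a.s.\ $D_U(u,v)>0$ for all such pairs.

\step{2}{Limits satisfy (W2)--(W4)}
In (W2), let $E$ be the union of $V^c$ and the hulls of $(U,s')$ that are not hulls of $(V,s)$. Each such hull leaves $V$ or has diameter larger than $s$, so $E$ is closed. The two approximate metrics agree once $E$ is collapsed, and hence so do their limits. By (W1), collapsing $E$ does not change the length of a path that avoids $E$. This gives (W2). Property (W4) holds before the limit and passes to it.

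For (W3), pass to a subsequence along which $a(r)=\lim r^\beta\ka_{\eps/r}/\ka_\eps$ exists for rational $r$. The bounds on $a$ follow from \eqref{eq:norm} and the monotonicity of $\ka_\eps$. By scaling, it suffices to prove the two implications for $\ka_\eps^{-1}d_\eps^\DD$, uniformly over small $\eps$. The first is \eqref{eq:holder}. If the second failed, some subsequential limit would vanish with positive probability at a pair $u\not\sim v$, contrary to Step~1.

\step{3}{Loop metrics}
By absolute continuity, the axioms apply to each $(U,s)$. Properties (W1) and (W4) follow at once. With $a(r)=r^\alpha$, covariance reduces (W3) to the unit disk, where it follows from (I) by compactness. For (W2), a common class has a simply connected rational polygonal neighborhood $O$ whose closure avoids the set $E$ of Step~2. The set $O^\star$ and the hulls in it are the same for both configurations. By (II), the two metrics agree near this class, and length is a local quantity.
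\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:exist} assuming Theorem~\ref{thm:weak}]
\step{1}{Convergence}
Fix an admissible $\beta$ and include $U$ in $\cU$. By uniform integrability, every subsequential limit satisfies $\EE[D_\DD(0,\partial\DD)]=1$. So $c=1$ for every pair in Proposition~\ref{prop:examples}(i). It follows that $\ka_\eps^{-1}d_\eps^U$ is Cauchy in probability, and that its limit $D^U_\Gamma$ is the same for all admissible $\beta$. The approximations are measurable in $(U,\Gamma)$, so the limit has a measurable version. Axiom (I) is (W1). Axiom (II) follows from $d^U_\eps/W^c=d_\eps^W$ by conditioning on $W$.

\step{2}{The exponent}
For $r>0$, the ratio $r^\beta\ka_{\eps/r}/\ka_\eps$ is the normalized expected distance from $0$ to the boundary in $B(0,r)$. So it converges to some $a(r)\in(0,\infty)$. The function $a$ is multiplicative and $a(r)/r^\beta$ is non-decreasing. Hence $a(r)=r^\alpha$ with $\alpha\ge\beta$, and $\ka_\eps$ is regularly varying with index $\beta-\alpha$.

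Passing to the limit in \eqref{eq:diam}, we see that when $B(z,20r)\subset U$, the $D^U_\Gamma$-diameter of $B(z,r)$ exceeds $CT^2r^\alpha$ with probability at most $Ce^{-T}$. By the Borel--Cantelli lemma,
\begin{equation}\label{eq:holder2}
D^U_\Gamma\text{ is a.s.\ locally $\alpha'$-H\"older in $U$ for every }\alpha'<\alpha .
\end{equation}

\step{3}{Conformal covariance}
Let $O$ be a rational polygon with $\overline O\subset U$, and let $\lambda>\sup_O|\phi'|$ be rational. A route from $x$ that costs less than $d_\eps^U(x,O^c)$ has all of its jump segments in $O$. So $d^U_\eps(x,y)<d^U_\eps(x,O^c)$ implies
\[
d^{\phi(U)}_{\lambda\eps}(\phi(x),\phi(y))\le\lambda^\beta d^U_\eps(x,y).
\]
Dividing by $\ka_{\lambda\eps}$ shows that $\phi$ is $\lambda^\alpha$-Lipschitz for the limiting metrics near every class contained in $O$. The analogous statement holds for $\phi^{-1}$. Thus $\phi\circ\gamma$ is locally Lipschitz. When $\gamma(t)$ is a single point, we may shrink $O$ to this point. So the speed of $\phi\circ\gamma$ is $|\phi'(\gamma(t))|^\alpha$ for almost every $t$, which is (III).

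\step{4}{The ranges of $\alpha$ and $\beta$}
Cover a fixed segment in $U$ by $O(1/r)$ disks of radius $r$. By \eqref{eq:covering}, the expected number of them that lie in no grain of $\omega_U$ is $O(r^{-1+\theta b_0})$. If $\alpha>1-\theta b_0$, then \eqref{eq:holder2} gives distance zero between the endpoints of every such segment, contrary to (I). So $\alpha<1$.

Finally, suppose that some $\beta<\alpha$ is not admissible. By Lemma~\ref{lem:adm} and \eqref{eq:holder2}, the two short sides of a fixed small rectangle in $\DD$ are a.s.\ at distance zero, so they meet a common hull. But by Corollary~\ref{cor:small}, all hulls are smaller than this rectangle with positive probability. So every $\beta<\alpha$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique} assuming Theorem~\ref{thm:weak}]
Include $U$ in $\cU$ and apply Theorem~\ref{thm:weak} to the pair given by Proposition~\ref{prop:examples}(ii). The constant $c$ can be read off in $\DD$, so it does not depend on $U$. Comparing two disks of different radii gives $\widetilde\alpha=\alpha$.
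\end{proof}

\section{Covering geodesics by good squares}\label{sec:cover}

From now on $(D,\wD)$ is a weak pair with scale functions $a,\widetilde a$, and $\beta$ is a growth exponent valid for both.

\subsection{Some local estimates}

We start with two consequences of (W1) and (W2).
\begin{enumerate}[label=(G\arabic*)]
\item For $s<s'$, the metric $D_U^{s'}$ is obtained from $D_U^s$ by collapsing the hulls of $(U,s')$ that contain a grain of diameter larger than $s$.
\item If $V\subset U$ and $D^s_V(u,v)<D^s_V(u,V^c)$, then $D^s_U(u,v)\le D^s_V(u,v)$.
\end{enumerate}
Indeed, in each case the geodesics concerned meet only finitely many hulls that are not common to the two configurations. Cut a geodesic at its successive first and last visits to these hulls and to $U^c$, and apply (W2) and continuity to the remaining pieces.

By (G1) and (W4), the triple $(\omega_U^s,D_U^s,\wD_U^s)$ has the law of $(\omega_U,D_U,\wD_U)$ conditioned on $\omega_U=\omega_U^s$. In particular, (W3) holds for $D_V^s$ with constants depending on $s/r$.

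A disk $V$ of radius $r$ is \emph{$(g,d,t)$-resistant} if $D_V^g(u,v)\ge t$ whenever $u\in V/2$ and $|u-v|\ge d$. We always take $g,d\le r/10$ and $t>0$. Resistance has the following consequence.
\begin{enumerate}[label=(G\arabic*),start=3]
\item If $V\subset U$ is $(g,d,t)$-resistant, then a hull of $(U,g)$ that meets $V/3$ either contains $V/3$ or is a hull of $(V,g)$ of diameter at most $2d$.
\end{enumerate}
Indeed, if the hull does not contain $V/3$, then its cluster meets $V/3$. If this cluster left $V$, it would contain a chain of $\omega_V^g$ from $V/3$ to the complement of $V/2$, which resistance forbids.

\begin{lemma}\label{lem:local}
For all $p,\delta\in(0,1/10]$ there are rational $\sigma,\tau>0$ with the following property. For each rational disk $V$ of radius $r\le1$, there is an event in $\cF_V$ of probability at least $1-p$ on which:
\begin{enumerate}[label=\textup{(\alph*)}]
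\item $D_U(u,v)\le\delta a(r)$ for all $U\supset V$ and all $u,v\in V/2$ with $|u-v|\le\tau r$;
\item $V$ is $(g,\delta r,\tau a(r))$-resistant for all $g\le\sigma r$;
\item distinct hulls of $(V,\infty)$ of diameter larger than $\sigma r$ are at $D_V$-distance at least $\tau a(r)$.
\end{enumerate}
Part \textup{(a)} also holds for $D_U^g$, with $\tau$ depending in addition on $g/r$.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:small}, we can choose $\sigma$ so that with high probability the hulls of $(V,\sigma r)$ have diameter less than $\delta r/2$. Then (W3) gives (b) for $g=\sigma r$, and (G1) gives it for smaller $g$. By (P3), the large hulls of $(V,\infty)$ are at positive Euclidean distance from each other and from $\partial V$. So (W3) gives (c), as well as a lower bound for $D_V(V/2,V^c)/a(r)$. Now (a) follows from the first implication in (W3) and from (G2). The same argument applies with a cutoff.
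\end{proof}

Fix $U\in\cU$, and let $V\subset U$ be a disk of radius $r$. A hull of $(U,\infty)$ is \emph{major for $V$} if it meets $V/4$, does not contain $V/4$, and has diameter larger than $r/100$. Let $N(V)$ be the number of major hulls.

\begin{lemma}\label{lem:short}
Suppose that $V$ satisfies \textup{(b)} and \textup{(c)} with $\delta\le1/100$. Let $\gamma$ be a $D_U$-geodesic. Let $I$ be a time interval during which $\gamma$ visits a one-point class in $V/8$, visits no major hull, and spends time less than $\tau a(r)$ in $V/4$. Then the trace of $\gamma|_I$ lies in $V/4$, and its one-point classes are covered by two sets of diameter at most $\delta r$.
\end{lemma}

\begin{proof}
Let $J$ be the component of the relatively open set $\{t\in I:\gamma(t)\subset V/4\}$ that contains the given visit to $V/8$. The classes visited during $J$ are classes of $(V,\infty)$. By (W2) and (c), at most one of them has diameter larger than $\sigma r$. Removing its time from $J$ leaves at most two intervals, on which $\gamma$ visits only classes of $(V,\sigma r)$. By (W2) and (b), each of the two has a trace of diameter at most $\delta r$.

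So the trace of $\gamma|_J$ has diameter at most $3r/100$. If $t\in I$ is an endpoint of $J$, then $\gamma(t)$ touches the closure of this trace and is not major. Hence it lies in $V/4$. It follows that $J=I$.
\end{proof}

\subsection{Good scales}

Let $K\ge128$ be a power of $2$, and write $r_k=K^{-k}$, $a_k=a(r_k)$ and $\widetilde a_k=\widetilde a(r_k)$. A disk is \emph{dyadic} if it has radius $2^{-j}$ and center in $2^{-j-10}\Z^2$ for some $j\ge0$. Let $\mathcal V_k^m(z)$ be the set of dyadic disks of radius at least $r_{k+m}$ contained in $B(z,10r_k)\setminus B(z,r_{k+m})$.

\begin{lemma}\label{lem:scales}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Given $K$, $m$ and $\eta>0$, there is $p>0$ with the following property. Suppose that each dyadic disk $V$ carries an event $\mathsf G(V)\in\cF_V$ of probability at least $1-p$. Then a.s., for all large $n$ and all $z\in U$, there are at most $\eta n$ levels $k\le n$ at which $\mathsf G(V)$ fails for some $V\in\mathcal V_k^m(z)$.
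\item Given $L$, there is $C(L)$, depending only on $L$ and $\kappa$, such that a.s., for all large $n$ and all $z\in U$,
\[
\sum_{j\le n}\sum_VN(V)\le C(L)\,n .
\]
The inner sum is over the dyadic disks $V\subset U$ of radius $2^{-j}$ contained in $B(z,L2^{-j})\setminus B(z,2^{-j})$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step{1}{Proof of (i)}
Fix $z$. Each family $\mathcal V^m_k(z)$ has at most $C(K,m)$ members. Levels that differ by more than $m$ use disjoint annuli. By (W4), more than $\eta n$ levels fail with probability at most $2^n(C(K,m)p)^{\eta n/(m+1)}$, which is at most $K^{-3n}$ for small $p$. The same bound holds for slightly enlarged annuli. We conclude by a union bound over a grid of mesh $r_{n+m+1}$ and the Borel--Cantelli lemma.

\step{2}{Proof of (ii)}
Let $V$ have radius $r$. The boundary of a major hull meets $W/4$ for one of boundedly many dyadic disks $W\subset V$ of radius $2^{-10}r$, and its cluster leaves $W$. So the cluster contains either a chain of $\omega_W$ crossing $(W/2)\setminus(W/4)$, or a grain that leaves $W$ and whose boundary meets $W/2$. Distinct hulls give distinct chains and grains. We bound the two contributions for a fixed $z$.

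The numbers of chains have exponential tails by (P4), and they are finitely dependent in $j$. So their sum $\Sigma$ satisfies $\EE[e^{\lambda\Sigma}]\le e^{Cn}$ for some $\lambda>0$.

A grain contributes a bounded amount at each scale. Suppose that it contributes at $i$ scales, the finest being $2^{-j}$. Then its boundary meets $B(z,L2^{-j})$ and its diameter is at least $c2^{i-j}$. By (P1) and (P2), such grains have mass at most $C2^{-b_1i}$. The exponential formula for Poisson processes gives the same moment bound for this contribution, provided $\lambda$ is small.

For large $C(L)$, the claimed inequality therefore fails at $z$ with probability at most $2^{-3n}$. We finish as in Step~1.
\end{proof}

\subsection{Counting squares along a geodesic}

Let $\gamma$ be a $D_U$-geodesic of length $\Delta>0$ that avoids $U^c$. Let $\mu$ be the image under $\gamma$ of Lebesgue measure on the times at which $\gamma$ is a single point. Let $S\subset U$ be the support of $\mu$. By continuity, every class visited by $\gamma$ meets $S$. A \emph{square of level $k$} is a half-open square of the grid $r_k\Z^2$. These squares form a forest in which each has $K^2$ children.

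\begin{proposition}\label{prop:cover}
For every sufficiently large $K$ there is a constant $C$, independent of $U$, such that a.s.\ the following holds for every $\gamma$ as above. There are families $\cQ_k$ of squares of level $k$ such that, for all large $k$ and $n$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\#\cQ_k\le C\Delta/a_k$;
\item each $z\in S$ lies in a square of $\cQ_j$ for all but at most $n/100$ levels $j\le n$;
\item each $Q\in\cQ_k$ contains a point $z_Q$ such that $\partial B(z_Q,2r_k)$ has $D_U$-diameter at most $Ca_k$ and $\wD_U$-diameter at most $C\widetilde a_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
\step{1}{Good squares}
Let $\eta=\beta/4000$. Let $\mathsf G(V)$ be the event of Lemma~\ref{lem:local} for both metrics, with $\delta=1/K$ and with $p$ small enough for Lemma~\ref{lem:scales}(i) with $m=1$. We only consider levels $k\ge k_0$, where $20r_{k_0}$ is less than the distance from $S$ to $U^c$.

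Say that level $k$ is \emph{good for $z$} if $\mathsf G(V)$ holds for all $V\in\mathcal V^1_k(z)$ and
\begin{equation}\label{eq:major}
\sum_VN(V)\le 4C(10)\eta^{-1}\log_2K .
\end{equation}
Here the sum is over dyadic disks of some radius $r\in[r_{k+1},r_k]$ contained in $B(z,10r)\setminus B(z,r)$. By Lemma~\ref{lem:scales}, for large $n$ each $z\in S$ has at most $2\eta n$ levels $k\le n$ that are not good.

A square $Q$ of level $k$ is \emph{good} if this level is good for some $z_Q\in Q$, and \emph{bad} otherwise. Good squares satisfy (iii). Indeed, the circle is covered by boundedly many disks $V/4$ with $V\in\mathcal V^1_k(z_Q)$ of radius $r_k/2$, and Lemma~\ref{lem:local}(a) applies to each.

\step{2}{Light good squares have few children meeting $S$}
Call $Q$ \emph{light} if its $10r_k$-neighborhood has $\mu$-mass less than $\tau a_{k+1}$, and \emph{heavy} otherwise. There are at most $C\Delta/a_k$ heavy squares of level $k$.

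Let $Q$ be light and good. The set $Q\setminus B(z_Q,10r_{k+1})$ is covered by the disks $V/8$, where $V$ ranges over the $O(\log K)$ disks in \eqref{eq:major}. Fix one of them. The geodesic visits each major hull at most once, so these visits cut it into at most $N(V)+1$ intervals. Since $Q$ is light, Lemma~\ref{lem:short} applies to each interval that visits a one-point class in $V/8$. Hence $S\cap(V/8)$ is covered by $2N(V)+2$ sets of diameter at most $r_{k+1}$.

It follows that at most $M_0=C_0\eta^{-1}\log K$ children of $Q$ meet $S$, where $C_0$ does not depend on $K$. We take $K$ so large that
\begin{equation}\label{eq:K}
4M_0\le K^{\beta/2}.
\end{equation}

\step{3}{Definition of $\cQ_k$ and proof of (ii)}
A square of level $k$ is \emph{clean} if, for every $1\le i\le k-k_0$, at most $\beta i/4$ of its $i$ nearest strict ancestors are bad. Let $\cQ_k$ consist of the clean good squares of level $k$ that meet $S$.

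Fix $z\in S$. Take the largest $k\le n$ at which its square is not clean, choose a violating $i$, and discard the levels in $(k-i,k]$. Repeat with the remaining levels. The intervals $[k-i,k)$ so obtained are disjoint, and more than a fraction $\beta/4$ of each is bad. So at most $8\eta n/\beta$ levels are not clean. This proves (ii).

\step{4}{Proof of (i)}
Consider the squares of $\cQ_k$ whose nearest heavy strict ancestor has level $k-i$. Fix this ancestor, and fix which of the intermediate ancestors are bad; there are at most $2^i$ such patterns. When we descend towards $S$, the heavy square and the bad squares offer at most $K^2$ choices each, and all others offer at most $M_0$. By \eqref{eq:K}, each heavy ancestor therefore accounts for at most
\[
2^iK^2K^{\beta i/2}M_0^i\le K^22^{-i}K^{\beta i}
\]
squares. Since $a_{k-i}\ge K^{\beta i}a_k$, summing over the heavy ancestors and over $i$ gives at most $C\Delta/a_k$. In the same way, the number of squares with no heavy ancestor is $O(2^{-k}K^{\beta k})=o(1/a_k)$.
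\end{proof}

\subsection{Bi-Lipschitz equivalence}

\begin{proposition}\label{prop:bilip}
There is a deterministic $C$ such that $C^{-1}D_U\le\wD_U\le CD_U$ a.s.\ for all $U\in\cU$. The ratio $\widetilde a/a$ is bounded above and below.
\end{proposition}

\begin{proof}
\step{1}{Selecting a cover}
Suppose that $\widetilde a_k\le\lambda a_k$ on a set $\Lambda$ of levels with upper density at least $1/3$. Let $\gamma$ be as in Proposition~\ref{prop:cover}, and consider the squares of $\cQ_k$ with $k\in\Lambda\cap[n/100,n]$. For infinitely many $n$, each point of $S$ lies in at least $n/5$ of them. For $1\le j\le n/5$, those with exactly $j-1$ strict ancestors in this collection cover $S$. These covers have no square in common. By (i), one of them satisfies
\begin{equation}\label{eq:cover}
\sum_Q\widetilde a_{k(Q)}\le C\lambda\Delta,
\end{equation}
where $k(Q)$ is the level of $Q$.

\step{2}{Following the circles}
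Take the closed disks $\overline B(z_Q,2r_{k(Q)})$ of this cover, and keep those that are maximal for inclusion. Every class visited by $\gamma$ meets one of them, and the times at which $\gamma$ meets a given disk form a closed set. By connectedness, the endpoints $x,y$ of $\gamma$ are linked by a sequence of distinct disks in which consecutive disks meet a common class.

For consecutive disks, either the boundary circles intersect, or the disks are disjoint and this class meets both circles. In both cases the circles are at $\wD_U$-distance zero. By (iii), \eqref{eq:cover} and the continuity of $\wD_U$ at the two ends, letting $n\to\infty$ gives $\wD_U(x,y)\le C\lambda\Delta$. A geodesic visits $U^c$ at most once, so by continuity $\wD_U\le C\lambda D_U$ everywhere.

\step{3}{Conclusion}
Suppose that no $\lambda$ satisfies the assumption of Step~1. Then, for every $\lambda$, we have $a_k\le\widetilde a_k/\lambda$ on a set of upper density at least $1/3$. Exchanging the two metrics gives $D_U\le C\wD_U/\lambda$ for all $\lambda$, which contradicts (W1). So $\wD_U\le CD_U$, and the reverse bound follows by symmetry. Finally, by (W3), the distance from the center of a disk of radius $r$ to its boundary is comparable to $a(r)$ with high probability. The same holds for $\widetilde a$, which gives the last claim.
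\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:geom} assuming Theorem~\ref{thm:weak}]
Add $\infty$ to $U^c$. The classes then form an upper semicontinuous decomposition of the sphere into continua that do not separate it. By Moore's theorem \cite{Moo25}, the quotient is a sphere. H\"older continuity is \eqref{eq:holder2}.

For the dimension we may assume that the geodesic avoids $U^c$. Applying \eqref{eq:cover} to the pair $(D,D)$ with $a(r)=r^\alpha$ shows that $S$ has finite $\alpha$-dimensional Hausdorff measure. Conversely, $\mu(B(z,r))$ is at most the $D$-diameter of $B(z,r)$. So \eqref{eq:holder2} and the mass distribution principle give the lower bound.
\end{proof}

\section{Equality of the Lipschitz constants}\label{sec:opt}

\subsection{Outline and setup}

By Proposition~\ref{prop:bilip} we may take $\widetilde a=a$. Let $c_*$ and $C_*$ be the optimal deterministic constants such that
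\[
c_*D_U\le\wD_U\le C_*D_U\quad\text{a.s.\ for all }U\in\cU .
\]
By conditioning, the same bounds hold with any cutoff. We must show that $c_*=C_*$.

If $c_*<C_*$, then the ratio of the two distances across a narrow gap between two slits cannot be close to both constants. Suppose that it is often not close to $C_*$. By deleting finitely many grains and adding two, we force a $D$-geodesic through such a gap. This has a bounded cost in probability, so $D$-geodesics already spend a positive fraction of their length in such gaps. That contradicts the optimality of $C_*$. The next two lemmas provide the gaps and the places where they can be used.

\subsection{The distance between two slits}

For a rational disk $W=B(w,s)$ with $s\le1$, a cutoff $g$ and an integer $m_0$, let
\[
I_1=[w-s/4,\,w-m_0g],\qquad I_2=[w+m_0g,\,w+s/4],
\]
and set $G=D_W^g(I_1,I_2)$ and $\widetilde G=\wD_W^g(I_1,I_2)$.

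\begin{lemma}\label{lem:slits}
There are constants $m_0,L_0,\lambda$ such that, whenever $s\ge L_0g$, both $G$ and $\widetilde G$ lie in $[\lambda^{-1}a(g),\lambda a(g)]$ with probability at least $1/2$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:bilip} it suffices to treat $G$. Once $m_0$ is fixed, the upper bound follows from Lemma~\ref{lem:local}(a) with cutoff $g$ in the disk $B(w,4m_0g)$.

For the lower bound, consider the disks $B=B(z,bg)$ with $z\in w+(bg/20)\Z^2$, where $b$ is a large integer. By Lemma~\ref{lem:local}(b), we can choose $b$ and $\tau$ so that each is $(g,bg/20,\tau a(g))$-resistant with probability as close to $1$ as we like. The range of dependence, in lattice steps, does not depend on $b$.

We look for a lattice circuit of resistant sites in $W/2$ that surrounds $I_1$ and separates it from $I_2$. If there is none, then a $*$-connected sequence of non-resistant sites joins the vicinity of $I_1$ to that of $I_2\cup\partial(W/2)$. If this sequence starts $j$ steps from the inner tip of $I_1$, it has at least $c(j+m_0/b)$ sites. By the Peierls bound, summed over $j$, the circuit exists with probability at least $9/10$ when $m_0$ and then $L_0$ are large. By Corollary~\ref{cor:small}, we may also assume that with probability at least $9/10$ all hulls of $(W,g)$ have diameter less than $s/10$.

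Suppose that both events occur. By (G3), a hull containing $B/3$ for one disk of the circuit would do so for the next disk, and hence for all of them. This is excluded by its diameter. So for each disk $B$ of the circuit, the classes meeting $B/3$ are common to $(B,g)$ and $(W,g)$. A geodesic from $I_1$ to $I_2$ meets $B/8$ for one of these disks and moves a Euclidean distance $bg/20$ from there. By (W2), its length is at least $\tau a(g)$.
\end{proof}

\subsection{Disks that carry length}

\begin{lemma}\label{lem:heavy}
For $K$ as in Proposition~\ref{prop:cover}, there are constants $m,M,c_1,p>0$, independent of $U$, with the following property. Let $\mathsf G(V)\in\cF_V$ have probability at least $1-p$ for each dyadic disk $V$. For a $D_U$-geodesic $\gamma$ between distinct hulls that avoids $U^c$, let $H_k$ be the number of dyadic disks $V\subset U$ of radius $r_{k+m}$ such that
\begin{equation}\label{eq:heavy}
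\mu(V/8)\ge c_1a_k,\qquad N(V)\le M,\qquad\mathsf G(V)\text{ holds}.
\end{equation}
Almost surely, for every such $\gamma$, all large $n$, and every set $\Lambda$ of at least $n/2$ levels in $[1,n]$,
\[
\sum_{k\in\Lambda}a_kH_k\ge c_1\Delta n .
\]
The same constants can be used after exchanging $D$ and $\wD$.
\end{lemma}

\begin{proof}
Let $C$ be the constant of Proposition~\ref{prop:cover}, and let $Q\in\cQ_k$ with $k$ large. The end hulls of $\gamma$ do not fit in $B(z_Q,2r_k)$. So the first and last classes of $\gamma$ that meet the closed disk also meet its boundary. By (iii), $\mu(B(z_Q,2r_k))\le Ca_k$. In particular,
\begin{equation}\label{eq:mass}
\mu(Q)\le Ca_k\qquad\text{and}\qquad\mu(B(z,r_k/2))\le Ca_k\quad\text{for }z\in Q .
\end{equation}
Choose $m$ so that $Ca_{k+m-1}\le a_k/(200C)$ for all $k$. Call a pair $(z,k)$, with $z\in S$, \emph{typical} if:
\begin{itemize}
\item $z$ lies in some $Q\in\cQ_k$ with $\mu(Q)\ge a_k/(100C)$;
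\item $z$ lies in a square of $\cQ_{k+m-1}$;
\item every $V\in\mathcal V_k^m(z)$ of radius $r_{k+m}$ satisfies $\mathsf G(V)$ and $N(V)\le M$.
\end{itemize}
By Proposition~\ref{prop:cover}(i), the squares of $\cQ_k$ of smaller mass carry at most $\Delta/100$ in total. Proposition~\ref{prop:cover}(ii) and Lemma~\ref{lem:scales} control the other conditions, provided $p$ is small and $M$ is large. For large $n$ we obtain
\[
\sum_{k\le n}\mu\{z:(z,k)\text{ is not typical}\}\le\Delta n/10 .
\]

If $(z,k)$ is typical, then by \eqref{eq:mass} the set $Q\setminus B(z,r_{k+m-1}/2)$ has mass at least $a_k/(200C)$. It is covered by boundedly many disks $V/8$ with $V$ as in the third condition. One of them satisfies \eqref{eq:heavy} if $c_1$ is small. Each $V$ arises from boundedly many squares $Q$, each of mass at most $Ca_k$. So $a_kH_k\ge c\,\mu\{z:(z,k)\text{ is typical}\}$. Sum over $\Lambda$ and decrease $c_1$ if necessary.
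\end{proof}

\subsection{Forcing a geodesic through a gap}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Suppose that $c_*<C_*$.

\step{1}{Choice of constants}
Fix the constants of Lemmas~\ref{lem:slits} and~\ref{lem:heavy}. Let $V$ be a dyadic disk of radius $R=r_{k+m}$. We choose $h$ as a fixed multiple of $a(R)$, and then lengths $\rho>s>g>g'$, each equal to $R$ times a fixed negative power of $2$. By Lemma~\ref{lem:local}, we can do this in the order listed so that the following properties hold for both metrics on an event of $\cF_V$ of probability at least $1-p/2$, uniformly in $k$ and $U\supset V$.
\begin{enumerate}[label=(\Alph*)]
\item The disk $V$ satisfies (b) and (c) of Lemma~\ref{lem:local} with $\delta=1/100$ and some $\tau$. We take $h$ with $10h<\tau a(R)$ and $20Mh<c_1a_k$.
\item We have $\rho\le R/100$, and $D_U(u,v)\le h/100$ for $u,v\in V/2$ with $|u-v|\le2\rho$.
\end{enumerate}
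Next we take $s\le\rho/100$ so small that the following is true. If the disks $B(w,s)$, $w\in4s\Z^2$, are marked independently with probability $1/4$, then with probability at least $1-p/2$ every disk of radius $\rho/20$ in $V$ contains a marked one.
\begin{enumerate}[label=(\Alph*),start=3]
\item The disk $V$ is $(g,s/8,\tau_1a(R))$-resistant. Here $\tau_1$ does not depend on $g$, so we can take $g$ small enough that $s\ge L_0g$ and $\lambda a(g)<\min\{\tau_1a(R),h/100\}$.
\item We have $D_U^g(u,v)\le\eta'a(g)$ for $u,v\in V/2$ with $|u-v|\le g'$. Here $\eta'>0$ is a small constant depending only on $\lambda$, $c_*$ and $C_*$.
\item At most $n_0$ grains of $\omega_V$ have diameter larger than $g$, where $n_0$ is a constant.
\end{enumerate}
By (W3), both $h$ and $a(g)$ are comparable to $a_k$.

\step{2}{Choice of the direction}
Let $C'=(c_*+C_*)/2$. Call a disk $W=B(w,s)$ \emph{favorable} if the event of Lemma~\ref{lem:slits} holds and $\widetilde G\le C'G$. Let $\Lambda$ be the set of levels $k$ at which this has probability at least $1/4$. At any other level, the event of Lemma~\ref{lem:slits} holds together with $G\le\widetilde G/C'$ with probability at least $1/4$, and $1/C'<1/c_*$.

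After exchanging the two metrics if necessary, we may thus assume that $\#(\Lambda\cap[1,n])\ge n/2$ for infinitely many $n$, where favorable disks are defined with some constant $C'<C_*$. For $k\in\Lambda$, let $\mathsf G(V)$ be the event of Step~1 together with:
\begin{enumerate}[label=(\Alph*),start=6]
\item Every disk of radius $\rho/20$ in $V$ contains a favorable disk $B(w,s)$ with $w\in4s\Z^2$.
\end{enumerate}
By (W4), $\PP[\mathsf G(V)]\ge1-p$. For all other dyadic disks, let $\mathsf G(V)$ be the sure event.

\step{3}{The resampling claim}
Fix $U\in\cU$ and rational points $x,y\in U$. Set
\[
\Delta=D_U(x,y),\qquad\Phi=C_*D_U(x,y)-\wD_U(x,y)\ge0 .
\]
Let $k\in\Lambda$, and let $V\subset U\setminus\{x,y\}$ be a dyadic disk of radius $R$. Let $\mathsf H(V)$ be the event that some $D_U$-geodesic from $x$ to $y$ satisfies \eqref{eq:heavy}. Let $\mathsf S(V)$ be the event that every $D_U$-geodesic $\gamma$ from $x$ to $y$ has a segment $\gamma|_{[t_1,t_2]}$ with trace in $V$ and
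\[
C_*(t_2-t_1)-\wD_U(\gamma(t_1),\gamma(t_2))\ge c_2a_k ,
\]
where $c_2>0$ is fixed in Step~4d. Segments in disjoint disks are disjoint, and dyadic disks of a given radius have bounded overlap. Hence
\begin{equation}\label{eq:gain}
a_k\,\#\{V:\mathsf S(V)\text{ holds}\}\le C\Phi .
\end{equation}

We now resample the grains of $\omega_V$ of diameter larger than $g$. Delete each with probability $1/2$, and add an independent Poisson process of such grains with intensity $\theta\nu/2$. Call the new configuration $\omega^*$. Define $D^*$ and $\wD^*$ from $D_U^g$ and $\wD_U^g$ by collapsing hulls as in (G1). By (W4), $(\omega^*_U,D^*,\wD^*)$ has the law of $(\omega_U,D_U,\wD_U)$.

We \emph{claim} the following. On $\mathsf H(V)$, with conditional probability at least $c>0$ given the original soup and metrics, the new configuration satisfies $\mathsf S(V)$ and
\begin{equation}\label{eq:stable}
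\Delta-4h\le\Delta^*\le\Delta,\qquad\Phi^*\le\Phi+4C_*h,\qquad D^*(x,\partial U)\ge D_U(x,\partial U)-4h .
\end{equation}
The constant $c$ does not depend on $k,V,U,x,y$.

\step{4}{Proof of the claim}
Let $\gamma$ be a geodesic that realizes $\mathsf H(V)$.

\step{4a}{A time far from the major hulls}
The geodesic spends time at most $20h$ within $D_U$-distance $10h$ of any one hull. By \eqref{eq:heavy} and (A), there is therefore a time $t$ at which $\gamma(t)$ is a point of $V/8$ at distance more than $10h$ from every major hull. Apply Lemma~\ref{lem:short} to the geodesics of length at most $10h$ starting from $\gamma(t)$. It shows that the closed $D_U$-ball of radius $10h$ around $\gamma(t)$ lies in $V/4$. In particular, $10h<t<\Delta-10h$. Let $Z$ and $Z'$ be the closed $D_U$-balls around $\gamma(t)$ of radii $h/2$ and $2h$.

\step{4b}{Two arcs}
Let $P_1$ and $P_2$ be the traces of $\gamma$ on $[t-h,t]$ and $[t,t+h]$. By (B), the class $\gamma(t-h)$ is at Euclidean distance more than $\rho$ from $P_2$. By the boundary bumping theorem, $P_1$ has a subcontinuum $P_1'$ that meets $\gamma(t-h)$ and is at distance exactly $\rho$ from $P_2$. Let $z_1\in P_1'$ and $z_2\in P_2$ realize this distance, and let $z$ be their midpoint. The disk $B(z,\rho/2)$ avoids $P_1'\cup P_2$. By (F), there is a favorable disk $W=B(w,s)\subset B(z,\rho/20)$.

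Extend the two slits of $W$ horizontally to $\partial B(z,\rho/8)$. Continue them, keeping them apart, to the two points where $\partial B(z,\rho/4)$ meets $[z_1,z_2]$, and then radially to $z_1$ and $z_2$. From there follow $P_1'$ to $\gamma(t-h)$ and $P_2$ to $\gamma(t+h)$. Approximate these two connected sets by paths in the lattice $g\Z^2$ and erase loops. We obtain simple lattice arcs $T_1,T_2$ with the following properties.
\begin{itemize}
\item Each $T_i$ lies within distance $3\rho/2$ of $P_i$. The arc $T_1$ comes within $\rho$ of $\gamma(t-h)$, and $T_2$ comes within $\rho$ of $\gamma(t+h)$.
\item Their intersections with $\overline{W/4}$ are $I_1$ and $I_2$, in some order.
\item If $u\in T_1$, $v\in T_2$ and $|u-v|<s/8$, then $u,v\in W/4$.
\end{itemize}

Consider the following outcome of the resampling. The deleted grains are exactly those of diameter larger than $g$ that meet $Z$; these lie in $Z$, since $Z$ is a union of classes. Exactly two grains $\ell_1,\ell_2$ are added, and $\ell_i$ contains $T_i$ and lies within distance $g'$ of it. Up to scaling and translation, there are only finitely many possible pairs $(T_1,T_2)$. So by (P1) and (E), this outcome has probability at least some $c>0$. We assume from now on that it occurs. By (B),
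\begin{equation}\label{eq:close}
\text{every point of $\ell_i$ is within $D_U$-distance $h/100$ of $P_i$.}
\end{equation}

\step{4c}{The distance between the arcs}
No hull of $(U,g)$ contains $V/3$, since $\gamma(t)$ is a one-point class. Let $u\in T_1\cup T_2$. By (C), the open $D_V^g$-ball of radius $\tau_1a(R)$ around $u$ lies in $B(u,s/8)$. By (G3), its classes are also classes of $(U,g)$. If $u\in\overline{W/4}$, they are classes of $(W,g)$ as well. By (W2), the corresponding distances from $u$ agree up to the value $\tau_1a(R)$. The same holds for $\wD$. Since $G,\widetilde G<\tau_1a(R)$, the properties of the arcs give
\begin{equation}\label{eq:gap}
D_U^g(T_1,T_2)=G,\qquad\wD_U^g(T_1,T_2)=\widetilde G .
\end{equation}

Let $D^\circ$ be the metric defined as in (G1) after the deletions and before the additions. Then $D_U\le D^\circ\le D_U^g$. Its lengths agree with those of $D_U$ outside $Z$ and with those of $D_U^g$ inside $Z$.

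A $D^\circ$-geodesic from $T_1$ to $T_2$ has length at most $G<h/100$. By \eqref{eq:close}, its ends are within $D_U$-distance $h/100$ of $\gamma(t')$ and $\gamma(t'')$ for some $t'\le t\le t''$. Then $t''-t'\le3h/100$, so this geodesic lies in $Z$. Hence $D^\circ(T_1,T_2)=G$. By (D),
\begin{equation}\label{eq:gap2}
0<G-2\eta'a(g)\le D^\circ(\ell_1,\ell_2)\le h/100 .
\end{equation}

\step{4d}{The new geodesics}
Let $A_i$ be the union of $\ell_i$ and the hulls of the intermediate configuration that meet it. These continua are disjoint by \eqref{eq:gap2}, and they lie in $Z'\subset V/4$. By \eqref{eq:close}, the function $D_U(x,\cdot)$ is at most $t+h/100$ on $A_1$. On the other hand, $\ell_2$ is joined to $y\notin V$ by a connected set on which this function exceeds $t+h/2$. So $A_1$ does not surround $A_2$. By symmetry, $A_2$ does not surround $A_1$.

The new hulls are therefore the fillings $A_1^*,A_2^*$ of $A_1,A_2$. They are disjoint and lie in $V/4$. A path from outside enters $A_i^*$ through $A_i$, so its $D^\circ$-distance to $A_i^*$ equals its distance to $\ell_i$. The metric $D^*$ is $D^\circ$ with $A_1^*$ and $A_2^*$ collapsed.

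The parts of $\gamma$ before $t-h$ and after $t+h$ stay at distance $h/2$ from $Z$. Together with (B) and \eqref{eq:close}, this gives
\begin{align*}
D^\circ(x,\ell_1)&\le t-\tfrac{99}{100}h,& D^\circ(\ell_2,y)&\le\Delta-t-\tfrac{99}{100}h,\\
D^\circ(x,\ell_2)&\ge t-\tfrac1{100}h,& D^\circ(\ell_1,y)&\ge\Delta-t-\tfrac1{100}h .
\end{align*}
Also $D^\circ(x,y)\ge\Delta$. By \eqref{eq:gap2}, travelling from $x$ to $y$ through $A_1^*$ and then $A_2^*$ is strictly shorter than using one of them, neither, or both in the other order. So every $D^*$-geodesic from $x$ to $y$ does this, and $\Delta^*\le\Delta$. Its segment between the two hulls has length $D^\circ(\ell_1,\ell_2)\le h/100$ and lies in $V$. By \eqref{eq:gap} and \eqref{eq:gap2}, and since $W$ is favorable,
\[
C_*D^*(A_1^*,A_2^*)-\wD^*(A_1^*,A_2^*)\ge(C_*-C')G-2C_*\eta'a(g)\ge c_2a_k
\]
for a constant $c_2>0$, provided $\eta'$ was chosen small enough. This is $\mathsf S(V)$.

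Finally, a path from $x$ to $y$ or to $\partial U$ has its old lengths before its first visit to $Z'$ and after its last visit. The set $Z'$ has $D_U$-diameter at most $4h$ and $\wD_U$-diameter at most $4C_*h$. This gives the remaining bounds in \eqref{eq:stable} and proves the claim.

\step{5}{Conclusion of the proof}
For positive rationals $u,v,v'$, let
\[
\mathsf E=\{\Phi\le u,\ \Delta\ge v,\ D_U(x,\partial U)\ge\Delta+v'\}.
\]
Let $\mathsf E_k$ be the same event with $(u,v,v')$ replaced by $(u+4C_*h,\,v-4h,\,v'-4h)$. These events decrease to $\mathsf E$ as $k\to\infty$. The claim gives $\PP[\mathsf S(V)\cap\mathsf E_k]\ge c\,\PP[\mathsf H(V)\cap\mathsf E]$. Summing over $V$ and using \eqref{eq:gain}, we get for $k\in\Lambda$
\[
\EE\big[\one_{\mathsf E}\,a_k\,\#\{V:\mathsf H(V)\text{ holds}\}\big]\le C\,\EE[\Phi\one_{\mathsf E_k}] .
\]
The right-hand side converges to $C\,\EE[\Phi\one_{\mathsf E}]$.

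On $\mathsf E$, geodesics from $x$ to $y$ avoid $U^c$. The points $x$ and $y$ are a.s.\ interior to hulls, so for large $k$ no disk satisfying \eqref{eq:heavy} contains them. Sum the last display over $k\in\Lambda\cap[1,n]$, divide by $n$, and let $n\to\infty$ along the sequence of Step~2. Lemma~\ref{lem:heavy} and Fatou's lemma give
\[
c_3\,\EE[\Delta\one_{\mathsf E}]\le\EE[\Phi\one_{\mathsf E}],
\]
where $c_3>0$ does not depend on $U,x,y,u,v,v'$. Hence $\PP[\mathsf E]=0$ whenever $u<c_3v$.

It follows that a.s.\ $\wD_U(x,y)\le(C_*-c_3)D_U(x,y)$ for all rational $x,y$ with $D_U(x,y)<D_U(x,\partial U)$. By continuity and by subdividing geodesics, the same bound holds for all $x,y$. This is true for every $U\in\cU$, which contradicts the optimality of $C_*$. Therefore $c_*=C_*$.
\end{proof}

\end{document}
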